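# The structure of motives with modulus in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the triangulated category of effective motives with modulus in terms of Voevodsky's category, over any field of characteristic zero and with integral coefficients. The kernel of the functor to Voevodsky motives is the derived category of modules over an explicit algebra of differential operators, indexed by rational slopes $0<c<1$. A geometric motive with modulus is the same thing as a Voevodsky motive together with a perfect modification of its Hodge cohomology. We deduce a formula for all Hom groups and the cancellation theorem. We also identify motives of curves with modulus with complexes of Laumon 1-motives with slopes.

## 1. Introduction

Let $k$ be a field of characteristic zero. Motives of curves are Deligne 1-motives, both in Voevodsky's setting [Or] and in Nori's [ABV]. Ivorra and Yamazaki [IY] extended the second statement to curves with modulus and Laumon 1-motives, over number fields and with rational coefficients. They left open higher dimensions, general fields and integral coefficients.

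In arbitrary dimension, the available theory is the triangulated category $\mathbf{MDM}^{\rm eff}$ of Kahn, Miyazaki, Saito and Yamazaki [KMSY3]. It is generated by motives $M(X,D)$ of proper varieties $X$ with an effective Cartier divisor $D$ whose complement is smooth. There is a localization
$$\omega:\mathbf{MDM}^{\rm eff}\to\mathbf{DM}^{\rm eff},\qquad M(X,D)\mapsto M(X-|D|),$$
with a fully faithful right adjoint $\iota$. All phenomena that are not homotopy invariant come from the kernel $\mathcal N$ of $\omega$. We compute $\mathcal N$ and the way it is glued to $\mathbf{DM}^{\rm eff}$.

### Previous results

- Morphisms into $M(Y,E)$ are computed in $\mathbf{DM}^{\rm eff}$ when $Y$ is smooth and $E$ is empty [KMSY3] or reduced with strict normal crossings [Ma1].
- Matsumoto [Ma2] proved that $\mathcal N$ vanishes with finite coefficients.
- Kelly–Miyazaki [KM] and Koizumi [Ko] proved that Hodge cohomology with modulus is representable. This shows that $\mathcal N\ne0$.
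- Suslin homology of curves with modulus, and its relation to Witt vectors, were computed in [RY, KoM].
- Tensor products of $\mathbb G_a$ and $\mathbb G_m$ were computed at the level of reciprocity sheaves in [RSY, HS].
- Laumon 1-motives were related to logarithmic motives, which do not see multiplicities, in [BMS].

To my knowledge, neither the structure of $\mathcal N$ nor the groups $\operatorname{Hom}(-,M(Y,E)[*])$ for non-reduced $E$ were known.

### Results

A *slope* is a rational number $c$ with $0<c<1$. Differential forms are absolute, that is, taken over $\mathbb Q$. For $q\ge0$ there is a sheaf with transfers $\Omega^q_c$ whose value on a smooth $X$ with a divisor $D$ of strict normal crossings support is
$$\Omega^q_c(X,D)=\Gamma\bigl(X,\Omega^q_X(\log|D|)(\lfloor cD\rfloor)\bigr).\tag{1.1}$$

Let $R$ be the graded ring generated by $\Omega^*_k$ and an element $\partial$ of degree one, with relations $\partial^2=0$ and $\partial\alpha-(-1)^{\deg\alpha}\alpha\partial=d\alpha$. Thus $R^j=\Omega^j_k\oplus\Omega_k^{j-1}\partial$. For a number field, $R=k[\partial]/\partial^2$.

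Let $\mathcal A$ be the $\mathbb Q$-linear category whose objects are the pairs $(q,c)$, with $q\geq 0$ and $c$ a slope, and whose morphisms are
$$\mathcal A\bigl((p,a),(q,c)\bigr)=\begin{cases}R^{q-p}&a\le c,\\0&a>c.\end{cases}$$
It acts on the sheaves $\Omega^q_c$ by wedge products, exterior differentiation and inclusions.

**Theorem 1.1.** *The sheaves $\Omega^q_c$ are compact objects of $\mathbf{MDM}^{\rm eff}$, and they generate $\mathcal N$. One has $\Omega^q_c\cong\Omega^0_c(q)[q]$, and*
$$\operatorname{Hom}(\Omega^p_a,\Omega^q_c[i])=\begin{cases}\mathcal A((p,a),(q,c))&i=0,\\0&i\neq0.\end{cases}$$
*Consequently $\mathcal N$ is equivalent to the derived category of right $\mathcal A$-modules.*

For a motive $M$, let $H(M)$ be the complex of left $\mathcal A$-modules $(q,c)\mapsto R\operatorname{Hom}(M,\Omega^q_c)$. For $(X,D)$ as in (1.1), we show that $H(M(X,D))$ is
$$H(X,D):(q,c)\longmapsto R\Gamma\bigl(X,\Omega^q_X(\log|D|)(\lfloor cD\rfloor)\bigr).$$
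For $M_0\in\mathbf{DM}^{\rm eff}$, the complex $H(\iota M_0)$ is the usual logarithmic Hodge cohomology, independent of $c$. We use the natural stable $\infty$-categorical enhancements throughout.

**Theorem 1.2.** *Consider triples $(M_0,H,\varphi)$, where $M_0\in\mathbf{DM}^{\rm eff}_{\rm gm}$, $H$ is a complex of left $\mathcal A$-modules, and $\varphi:H(\iota M_0)\to H$ has perfect cone. Morphisms of triples are covariant in $M_0$ and contravariant in $H$. The functor*
$$M\longmapsto\bigl(\omega M,\ H(M),\ H(\iota\omega M)\to H(M)\bigr)$$
*is an equivalence from $\mathbf{MDM}^{\rm eff}_{\rm gm}$ to the $\infty$-category of such triples.*

**Corollary 1.3.** *Let $X,Y$ be smooth and proper, with divisors $D,E$ of strict normal crossings support and complements $X^\circ,Y^\circ$.*

1. *There is a fibre sequence*
$$R\operatorname{Hom}_{\mathcal A}\bigl(H(Y,E)/H(Y,|E|),H(X,D)\bigr)\to R\operatorname{Hom}(M(X,D),M(Y,E))\to R\operatorname{Hom}(M(X^\circ),M(Y^\circ)),$$
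*where the quotient denotes a cone.*
2. *(Cancellation.) The Tate twist is fully faithful on $\mathbf{MDM}^{\rm eff}$.*
3. *If $k$ is a number field, the groups $H_i(Y,E)=\operatorname{Hom}(\mathbb Z[i],M(Y,E))$ fit into an exact sequence*
$$\cdots\to H^i\bigl(Y,\mathcal O(E-|E|)/\mathcal O\bigr)^*\to H_i(Y,E)\to H_i^{\rm Sus}(Y^\circ)\to H^{i-1}\bigl(Y,\mathcal O(E-|E|)/\mathcal O\bigr)^*\to\cdots$$
4. *The compact part of $\mathcal N$ has a bounded t-structure whose heart contains all $\Omega^q_c[-q-1]$. Suppose that $\mathbf{DM}^{\rm eff}_{\rm gm}(k,\mathbb Q)$ has a bounded t-structure such that $H(\iota M_0)(q,c)$ lies in degrees $\ge-q$ for all $M_0$ in the heart and all $(q,c)$. Then the two glue to a bounded t-structure on $\mathbf{MDM}^{\rm eff}_{\rm gm}(k,\mathbb Q)$.*

The hypothesis in (4) is what Hodge theory predicts for the conjectural motivic t-structure. The last assertion of (4) is the only conditional statement in the paper.

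A *slope module* is a finitely presented contravariant functor $U$ from the ordered set of slopes to $k$-vector spaces. Write $U(0^+)$ for its value at small slopes. Let $\mathcal L$ be the abelian category of Laumon 1-isomotives $[L\to\mathsf G]$ with $L$ étale. Let $\mathcal L^{\rm sl}$ be the abelian category of objects of $\mathcal L$ equipped with a slope module $U$ and an isomorphism $U(0^+)\cong\mathsf G_{\rm uni}(k)$.

**Theorem 1.4.** *The thick subcategory of $\mathbf{MDM}^{\rm eff}_{\rm gm}(k,\mathbb Q)$ generated by pairs of dimension $\le1$ is equivalent to $D^b(\mathcal L^{\rm sl})$.*

Infinitesimal formal groups do not occur here. A modulus pair carries only one of the two divisors used in [IY].

**Method.** We first show that equivalences can be detected on valuation rings (§3). This is a modulus analogue of [V1, Thm. 4.1.2], using valuation rings as points in the spirit of [GK]. It lets us forget transfers and use pointwise tensor products. We then compute $M(\mathbb P^1,n\infty)$ (§5), compute its Tate twists by a cotangent complex argument (§6), and prove generation (§7).

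## 2. Conventions and quoted results

A *pair* $\mathcal X=(X,D)$ is a separated $k$-scheme of finite type with an effective Cartier divisor, such that $\mathcal X^\circ=X-|D|$ is smooth. It is *SNC* if $X$ is smooth and $|D|$ has strict normal crossings. We use the categories $\underline{\mathbf M}\mathbf{Sm}$ and $\underline{\mathbf M}\mathbf{Cor}$ of not necessarily proper pairs [KMSY3, §1]. Their tensor product is $(X,D)\otimes(Y,E)=(X\times Y,D\times Y+X\times E)$. Put $\square=(\mathbb P^1,\infty)$. Multiplication is a morphism $\square\otimes\square\to\square$.

Let $\mathcal D=\underline{\mathbf M}\mathbf{DM}^{\rm eff}$. It is the quotient of the derived category of additive presheaves on $\underline{\mathbf M}\mathbf{Cor}$ by two kinds of relations:

- the projections $\mathcal X\otimes\square\to\mathcal X$;
- the elementary Nisnevich squares over $X$, with the modulus pulled back.

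A complex is *local* if it is cube invariant and has the Mayer–Vietoris property for these squares. It is *null* if it is zero in $\mathcal D$. An *equivalence* is a map with null cone.

We use the following results.

**(F1)** A proper modification of $X$ that is an isomorphism over $\mathcal X^\circ$, with the modulus pulled back, is an isomorphism of pairs [KMSY3, Thm. 1.2.3]. Hence every pair has an SNC model.

**(F2)** $\mathbf{MDM}^{\rm eff}$ is the localizing subcategory of $\mathcal D$ generated by proper pairs, and $\mathbf{MDM}^{\rm eff}_{\rm gm}$ is its compact part [KMSY3, Thms. 3.3.1, 5.2.2]. For $F\in\mathbf{MDM}^{\rm eff}$ and $\mathcal T$ proper,
$$\operatorname{Hom}(M(\mathcal X\otimes\mathcal T),F)=\operatorname{colim}_{\mathcal X'}\operatorname{Hom}(M(\mathcal X'\otimes\mathcal T),F).$$
Here $\mathcal X'$ runs over the compactifications of $\mathcal X$, which are proper pairs with the same interior.

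Indeed, left Kan extension from proper pairs is the colimit over compactifications [KMSY3, Thm. 1.1.4]. It preserves local complexes, because compactification is monoidal and compatible with Mayer–Vietoris squares [KMSY3, Prop. 2.1.5, Thm. 1.3.12]. If $(X,D)$ is proper, the pairs $(X,nD)$ are cofinal among compactifications of $(X-|D|,\emptyset)$.

**(F3)** The right adjoint $\iota$ of $\omega:\mathcal D\to\mathbf{DM}^{\rm eff}$ is fully faithful and preserves sums. It sends a local complex $P$ to $P^\circ:\mathcal X\mapsto P(\mathcal X^\circ)$. For a proper SNC pair with $D$ reduced, $M(X,D)=\iota M(X-D)$ [KMSY3, Thm. 6.3.1], [Ma1, Thm. 7.1]. Thus $\iota$ is monoidal, lands in $\mathbf{MDM}^{\rm eff}$, and preserves compact objects.

**(F4)** Let $(X,D)$ be SNC. Let $X'\to X$ be the blow-up in a smooth centre $Z$ transversal to $|D|$, with exceptional divisor $Z'$. With the moduli pulled back, the complex $M(Z')\to M(Z)\oplus M(X')\to M(X)$ is null [KS].

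**(F5)** Let $F$ be a presheaf with transfers that restricts to a Nisnevich sheaf on the ambient space of each pair. Its localization at the Nisnevich squares has cohomology $\operatorname{colim}_{X'}H^*_{\rm Nis}(X',F)$ at $\mathcal X$, where $X'$ runs over the modifications in (F1) [KMSY1, §4], [KMSY3, §4].

Call a blow-up of an SNC pair *permissible* if its centre is smooth, connected, nowhere dense, and has normal crossings with $|D|$. The centre is then contained in $|D|$ or transversal to it. By Hironaka's principalization theorem, composites of permissible blow-ups are cofinal among proper birational modifications. Those with centres in the modulus are cofinal among the modifications in (F1).

**Lemma 2.1.** *Let $(X,D)$ be SNC of dimension $d$, and let $0\le D'\le D$. The cone of $M(X,D)\to M(X,D')$ lies in the thick subcategory generated by the objects*
$$M(\mathcal Z)\otimes\operatorname{Cone}\bigl(M(\mathbb P^1,n\infty)\to M(\mathbb P^1,n'\infty)\bigr),\qquad\dim\mathcal Z<d,\quad n\ge n'\ge0.$$
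*If $|D'|=|D|$, only $n'\ge1$ is needed.*

*Proof* (as in [Ma2, §4]). Change the multiplicity of one component $Z$ at a time. By [KS, Lemma 8], for all sufficiently small open $U\subset X$, the inclusion $Z\cap U\subset U$ and the zero section of $(Z\cap U)\times\mathbb A^1$ have a common étale neighbourhood, compatibly with the other components. Excision identifies the cone over $U$ with an object of the stated form. Mayer–Vietoris finishes the proof. ∎

## 3. A valuative criterion

A *point* is a pair $(V,e)$, where $V\supset k$ is a valuation ring with algebraically closed fraction field and $0\ne e\in V$. We write the valuation multiplicatively and put $r=|e|^{-1}\ge1$. The value group is divisible, so $r^c$ makes sense for $c\in\mathbb Q$. Both $V$ and $V[1/e]$ are strictly henselian.

By resolution of singularities, $V$ is the filtered union of smooth subalgebras $B\ni e$ such that $(\operatorname{Spec}B,\operatorname{div}e)$ is SNC. We call these *models*. The *stalk* of a presheaf $P$ is
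$$P(V,e)=\operatorname{colim}_BP(\operatorname{Spec}B,\operatorname{div}e).$$

For $\mathcal X=(X,D)$, let $\mathcal X(V,e)$ be the set of $x\in X(V)$ such that an equation $e_x$ of $x^*D$ divides $e$. By (F1) and the valuative criterion of properness, this is the stalk of the presheaf $h_{\mathcal X}$ represented by $\mathcal X$ on $\underline{\mathbf M}\mathbf{Sm}$. Moreover
$$\mathbb Z_{\rm tr}(\mathcal X)(V,e)=\mathbb Z[\mathcal X(V,e)].\tag{3.1}$$
To see this, note that a correspondence from a model is determined by its pullback to a zero-cycle over $\operatorname{Frac}V$. Each point of that cycle extends to a $V$-point of the normalized closure of a component. It therefore lies in $\mathcal X(V,e)$, by admissibility. Conversely, each element of $\mathcal X(V,e)$ spreads out to a morphism from a model.

**Proposition 3.1.** *A complex $K$ of presheaves of $\mathbb Q$-vector spaces with transfers is null if all its stalks are acyclic.*

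*Proof.* In Steps 1 and 2, $P$ is a presheaf of $\mathbb Q$-vector spaces with transfers whose stalks vanish.

*Step 1. If $W\supset k$ is a henselian valuation ring and $0\ne e\in W$, then $P(W,e)$, defined by the same colimit, is zero.*

Let $V$ be the integral closure of $W$ in an algebraic closure of its fraction field. It is a valuation ring. A section $s$ on a model $B\subset W$ dies on a model $B'$ with $B\subset B'\subset V$. Choose a model $B_1$ with $B\subset B_1\subset W$ over which the generators of $B'$ are integral.

Then $\operatorname{Spec}(B_1B')$ is a finite correspondence from $\operatorname{Spec}B_1$ to $\operatorname{Spec}B'$. It is admissible, since both moduli pull back to $\operatorname{div}e$. Its composite with $\operatorname{Spec}B'\to\operatorname{Spec}B$ is a positive multiple of $\operatorname{Spec}B_1\to\operatorname{Spec}B$. So $s$ dies on $B_1$.

*Step 2. Let $(X,D)$ be a connected SNC pair, and let $X'$ run over its iterated permissible blow-ups. Let $P_{X'}$ be the Nisnevich sheaf on $X'$ associated with $U\mapsto P(U,D|_U)$. Then $\operatorname{colim}_{X'}H^*_{\rm Nis}(X',P_{X'})=0$.*

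Each cohomology class comes from a subsheaf generated by finitely many sections $s\in P(U,D|_U)$, with $U$ étale over $X'$. It suffices to make one such $s$ vanish Nisnevich locally on $U''=U\times_{X'}X''$, for some $X''$ over $X'$.

Call $y\in U''$ *bad* if the Nisnevich germ of $s$ at $y$ is nonzero. An étale neighbourhood of $y$ with trivial residue extension has a section over a dense open subset of $\overline{\{y\}}$. Hence the bad locus is closed, and so compact, in the constructible topology. Bad points map to bad points.

If all bad loci were nonempty, there would be a compatible system of bad points $y''\in U''$. The union of the rings $\mathcal O_{U'',y''}$ is a local ring of an étale algebra over a valuation ring of $k(X)$, so it is a valuation ring. The section $s$ would be nonzero on its henselization, with $e$ a local equation of $D$. This contradicts Step 1.

*Step 3.* The complexes attached to Nisnevich squares and to the squares in (F4) have acyclic stalks. This follows from (3.1). A $V$-point not factoring through the open subscheme lifts uniquely to the étale neighbourhood, and a $V$-point not factoring through the centre lifts uniquely to the blow-up.

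Localizing $K$ at these two kinds of squares therefore changes neither its stalks nor its image in $\mathcal D$. So we may assume that $K$ sends both kinds to homotopy cartesian squares.

We show that $K(X,D)$ is acyclic for connected SNC pairs, by induction on $d=\dim X$. By (F1) and the induction hypothesis, $K(X,D)\to K(X',D|_{X'})$ is a quasi-isomorphism for each iterated permissible blow-up. Each $X'$ has a descent spectral sequence
$$H^p_{\rm Nis}(X',(H^qK)_{X'})\Rightarrow H^{p+q}K(X',D|_{X'}),\qquad0\le p\le d.$$
The colimit of the initial terms vanishes by Step 2. Hence $K(X,D)$ is acyclic. ∎

Now let $P$ be a complex of presheaves of $\mathbb Q$-vector spaces on $\underline{\mathbf M}\mathbf{Sm}$, *without* transfers. Let $[P]\in\mathcal D$ be the image of its derived left Kan extension to $\underline{\mathbf M}\mathbf{Cor}$. Thus $[\mathbb Q[h_{\mathcal X}]]=M(\mathcal X)\otimes\mathbb Q$.

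This functor is monoidal for derived Day convolution $\otimes$. We have
$$(P\otimes\mathbb Q[h_{\mathcal Y}])(V,e)=\bigoplus_{y\in\mathcal Y(V,e)}P(V,e/e_y).\tag{3.2}$$
The map from right to left is pullback along $(\mathrm{id},y)$. It is an isomorphism for representable $P$, hence for all $P$.

We also use the *pointwise* tensor product $(P\odot P')(\mathcal X)=P(\mathcal X)\otimes_{\mathbb Q}P'(\mathcal X)$, which commutes with stalks. The projections from $\mathcal X\otimes\mathcal Y$ give a natural map $P\otimes P'\to P\odot P'$. Tensor products over a presheaf of rings are always pointwise.

**Proposition 3.2.**

1. *Stalkwise quasi-isomorphisms are equivalences. If $P$ has transfers, then $[P]$ is the image of $P$ in $\mathcal D$. The functor $[-]$ is a localization onto the $\mathbb Q$-linear part of $\mathcal D$.*
2. *If $P$ is null, so is $P\odot P'$. If $P$ and $P'$ are moreover complexes of modules over a presheaf $S$ of commutative $\mathbb Q$-algebras, then $P\otimes^L_SP'$ is null.*
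3. *If $[P']\in\iota\mathbf{DM}^{\rm eff}$, then $P\otimes P'\to P\odot P'$ is an equivalence.*
4. *For any $\mathbb Q$-linear complex $P$ of presheaves with transfers on smooth $k$-schemes, $[P^\circ]=\iota P$.*

*Proof.* (1) By (3.1), the unit of the adjunction between adding and forgetting transfers is a stalkwise quasi-isomorphism on representables. It is then so on all complexes, and hence so is the counit. Apply Proposition 3.1.

(2) The complexes $P$ such that $P\odot P'$ is null for every $P'$ form a localizing subcategory. It contains the stalkwise acyclic complexes, and in particular the Nisnevich relations. By (1), it remains to show that it contains the cone of $\mathbb Q[h_{\mathcal X\otimes\square}]\to\mathbb Q[h_{\mathcal X}]$.

A *homotopy* on $P$ is a map $P\to P(-\otimes\square)$. Its evaluations at $0$ and $1$ agree in $\mathcal D$. A homotopy on $P$ induces one on $P\odot P'$, using the pullback $P'\to P'(-\otimes\square)$. Multiplication on $\square$ makes $h_{\mathcal X\otimes\square}\to h_{\mathcal X}$ a homotopy equivalence, which proves the first claim.

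The second claim follows from the bar construction, whose terms are $P\odot S^{\odot n}\odot P'$.

(3) Both products descend to the localization and preserve colimits. The map is an isomorphism on stalks for $P=\mathbb Q[h_{\mathcal X}]$ and $P'=\mathbb Q[h_{(Y,\emptyset)}]$. Now use (F3).

(4) The stalk of $\mathbb Q_{\rm tr}(Y)^\circ$ is $\mathbb Q[Y(V[1/e])]$. So $(-)^\circ$ takes Nisnevich relations to stalkwise acyclic complexes. It also takes $\mathbb A^1$-homotopies to homotopies. It therefore preserves equivalences, and (F3) applies. ∎

From now on we omit the brackets. Put $G(\mathcal X)=\mathcal O(\mathcal X^\circ)^\times$ and $G_{\mathbb Q}=G\otimes_{\mathbb Z}\mathbb Q$. By (4), $G_{\mathbb Q}=\mathbb Q(1)[1]$.

We shall meet complexes with an endomorphism $u$, induced by multiplying a coordinate by $2$. Put $\Lambda=\mathbb Q[u]_{(u-2)}$. Call such a complex $P$ *negligible* if $P\otimes_{\mathbb Q[u]}\Lambda$ is null. Negligible complexes are closed under cones. The localization is a mapping telescope, so $P$ is negligible if some polynomial $f(u)$ with $f(2)\ne0$ acts as zero on it in $\mathcal D$. A negligible complex on which $u=2$ is null.

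## 4. Forms with slopes

Let $c\ge0$ be rational. Define $\Omega^q_c(\mathcal X)$ as the group of forms $\eta\in\Omega^q(\mathcal X^\circ)$ such that, for every point $(V,e)$ and every $x\in\mathcal X(V,e)$, the form $x^*\eta$ is a sum of terms
$$a\,\operatorname{dlog}b_1\wedge\dots\wedge\operatorname{dlog}b_q,\qquad|a|\le r^c,\quad b_i\in V[1/e]^\times.$$

Absolute forms have transfers [KSY, Appendix A]. By (3.1), the transfer of a form is, at each point, a sum of pullbacks. Hence $\Omega^q_c$ has transfers, and these commute with the operators in $\mathcal A$.

This definition agrees with (1.1). A section of the right side of (1.1) satisfies the condition, since $\Omega^1_X(\log|D|)$ is locally generated by logarithmic differentials of functions invertible off $D$.

For the converse, take $V$ above the discrete valuation ring of a component of $D$, and let $e$ be an equation of $D$. In characteristic zero, logarithmic differentials commute with extensions of discrete valuation rings that are finite on fraction fields. So the coordinates of $\eta$ in a logarithmic basis have absolute value at most $r^c$. This is the required bound on the pole.

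Put $A_c=\Omega^0_c$ and $O=A_0$. Then
$$A_c(V,e)=\{a:|a|\le r^c\}.$$
By (1.1), the stalks of $\Omega^1_0$ are flat $V$-modules, and $A_c\otimes_O\bigwedge^q_O\Omega^1_0\to\Omega^q_c$ is an isomorphism on stalks.

The next proposition is a variant of the results of [KM, Ko]. We include the short proof.

**Proposition 4.1.** *For $0\le c<1$ and $(X,D)$ SNC,*
$$R\operatorname{Hom}_{\mathcal D}(M(X,D),\Omega^q_c)=R\Gamma\bigl(X,\Omega^q_X(\log|D|)(\lfloor cD\rfloor)\bigr).$$

*Proof.* By (F5), we must show that the right side is cube invariant and invariant under permissible blow-ups $\pi:X'\to X$ with centre $Z\subset|D|$.

Write $H^*(\mathcal X,\Omega^\bullet_c)$ for the sum over $q$ of its cohomology groups. The cohomology of line bundles on $\mathbb P^1$ gives, for $n\ge1$,
$$\begin{aligned}H^*(\mathcal X\otimes(\mathbb P^1,n\infty),\Omega^\bullet_c)&=H^*(\mathcal X,\Omega^\bullet_c)\otimes_{\mathbb Q}\langle1,\ t^j,\ t^j\operatorname{dlog}t:1\le j\le cn\rangle,\\H^*(\mathcal X\otimes(\mathbb P^1,0+\infty),\Omega^\bullet_c)&=H^*(\mathcal X,\Omega^\bullet_c)\otimes_{\mathbb Q}\langle1,\ \operatorname{dlog}y\rangle.\end{aligned}\tag{4.1}$$
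The case $n=1$ is cube invariance.

For the blow-up, write locally $Z=\{x_1=\dots=x_m=0\}$, where $x_1,\dots,x_s$ define the components of $D$ containing $Z$. Let $Z'$ be the exceptional divisor. Then $\lfloor c\pi^*D\rfloor=\pi^*\lfloor cD\rfloor+bZ'$ with $0\le b<s$. Put $\Delta=|D|$ and $\Delta'=|\pi^*D|$. By the projection formula, it suffices to prove
$$R\pi_*\Omega^q_{X'}(\log\Delta')(bZ')=\Omega^q_X(\log\Delta)\qquad(0\le b<s).$$

We induct on $m-s$. If $s=m$, then $\Omega^q_{X'}(\log\Delta')=\pi^*\Omega^q_X(\log\Delta)$ and $R\pi_*\mathcal O(bZ')=\mathcal O$. If $s<m$, put $T=\{x_m=0\}$. Compare the residue sequence
$$0\to\Omega^q_X(\log\Delta)\to\Omega^q_X(\log(\Delta+T))\to\Omega^{q-1}_T(\log\Delta|_T)\to0$$
with the corresponding sequence on $X'$, twisted by $bZ'$. The induction hypothesis applies to the last two terms. ∎

## 5. The motive of $(\mathbb P^1,n\infty)$

**Theorem 5.1.** *For $n\ge1$, the functions $1,t,\dots,t^{n-1}$ give an isomorphism, with integral coefficients,*
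$$M(\mathbb P^1,n\infty)\cong\mathbb Z\oplus\bigoplus_{i=1}^{n-1}A_{i/n}.$$
*For every slope $c$, the map $[x]\mapsto(1,x,x^2,\dots)$ is an equivalence*
$$\mathbb Q[A_c]\to\mathbb Q\oplus\bigoplus_{1\le i<1/c}A_{ic}.$$

Here $\mathbb Q[A_c]$ is free on the underlying presheaf of sets. The operator $u:[x]\mapsto[2x]$ acts on $A_{ic}$ by $2^i$. The proof uses linear interpolation of polynomials, as in [Ma2, §3].

*Proof.* Let $0<c\le1$. Let $E_c(\mathcal X)$ be the multiplicative group of quotients $P/Q$ of polynomials of the form $1+\sum_{i\ge1}a_iT^i$, with $a_i\in A_{ic}(\mathcal X)$.

Effective finite correspondences from $\mathcal X^\circ$ to $\mathbb A^1$ are given by monic polynomials $t^m+a_1t^{m-1}+\dots+a_m$. Over a valued field, all roots have absolute value at most $r^c$ if and only if $|a_i|\le r^{ic}$ for all $i$. So $E_c$ is the group of correspondences whose pullback to every point is supported in $A_c(V,e)$, modulo the constant correspondence $0$.

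It follows that $E_c$ has transfers, and that its stalks are $\mathbb Z[A_c(V,e)]/\mathbb Z[0]$. The modulus condition is tested on valuations, so $\mathbb Z_{\rm tr}(\mathbb P^1,n\infty)=\mathbb Z\oplus E_{1/n}$.

Put $N=\lceil1/c\rceil$. Power sums of the roots define a map
$$E_c\to\bigoplus_{1\le i<N}A_{ic}.$$
It respects transfers, as one checks on stalks. Newton's identities have rational coefficients and are homogeneous when $a_i$ has weight $i$. So the map is surjective, and its kernel is $K=\{f\in E_c:f\equiv1\bmod T^N\}$. Both assertions follow once we show that $K$ is null.

If $b\ge1$ and $a\in A_b(\mathcal X)$, then $sa\in A_b(\mathcal X\otimes\square)$, where $s$ is the coordinate of $\square$. For $f=P/Q\in K(\mathcal X)$, the polynomial $P-Q$ is divisible by $T^N$. Therefore
$$1+s(f-1)=\frac{Q+s(P-Q)}Q\in K(\mathcal X\otimes\square).\tag{5.1}$$

This contraction is not additive, so we use it only to prove surjectivity. Let $K_j(\mathcal X)\subset K(\mathcal X\otimes\square^{\otimes j})$ consist of the elements equal to $1$ on all faces $s_i=0,1$. Let $L_j(\mathcal X)\subset K_j(\mathcal X\otimes\square)$ consist of the elements equal to $1$ at $s=0$. By (5.1), evaluation at $s=1$ gives exact sequences of presheaves with transfers
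$$0\to K_{j+1}\to L_j\to K_j\to0.$$
Each $L_j$ is null, by the additive homotopy $f(s)\mapsto f(ss')$. So $K=K_0$ has a left resolution by null presheaves, and is null. ∎

In particular, for every slope $c$, the object $A_c$ is compact and lies in $\mathcal N$.

## 6. Tate twists

**Theorem 6.1.** *For every slope $c$, the map $a\otimes b_1\otimes\dots\otimes b_q\mapsto a\operatorname{dlog}b_1\wedge\dots\wedge\operatorname{dlog}b_q$ is an isomorphism*
$$A_c(q)[q]=A_c\otimes G_{\mathbb Q}^{\otimes q}\xrightarrow{\ \sim\ }\Omega^q_c\quad\text{in }\mathcal D.$$

The corresponding statement for reciprocity sheaves is due to [RSY]. A link with Hochschild homology at that level appears in [HS].

*Proof.* Write $A=A_c$. Let $\mathsf M=O\cap G$, a presheaf of multiplicative monoids. Put $S=\mathbb Q[\mathsf M]$ and $u=[2]\in S$. There is a ring map $S\to O$, sending $u$ to $2$.

*Step 1. Multiplication $A\otimes^L_SO\to A$ is an equivalence.*

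Let $A^\times=A\cap G$, and consider the $S$-linear maps
$$\mathbb Q[A^\times]\to\mathbb Q[A]\to A.$$
The second has negligible cone, by Theorem 5.1.

Every non-unit of $V[1/e]$ lies in $V$, hence in $A(V,e)$. So the cone of the first map is stalkwise isomorphic to $(\mathbb Q_{\rm tr}(\mathbb A^1)/\mathbb Q_{\rm tr}(\mathbb G_m))^\circ$. Multiplication by $2$ acts unipotently on $M(\mathbb A^1)=\mathbb Z$ and on $M(\mathbb G_m)=\mathbb Z\oplus\mathbb Z(1)[1]$. By Proposition 3.2(4), this cone is negligible too.

Since $O$ is a module over $S\otimes_{\mathbb Q[u]}\Lambda$, Proposition 3.2(2) shows that
$$\mathbb Q[A^\times]\otimes^L_SO\to A\otimes^L_SO$$
is an equivalence. On stalks, $A^\times=e^{-c}\mathsf M$ is a free $\mathsf M$-set of rank one, and $A=e^{-c}V$. So the composite $\mathbb Q[A^\times]\otimes^L_SO\to A$ is a stalkwise quasi-isomorphism. This proves Step 1.

*Step 2. The complex $A\otimes^L_O\mathbb L_{O/S}$ is null*, where $\mathbb L$ denotes the cotangent complex.

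Let $P_\bullet\to O$ be the standard simplicial resolution by polynomial $S$-algebras. Form the Hochschild complex of $P_\bullet$ over $S$ with coefficients in $A$. Its $n$-th column is
$$A\otimes_SP_\bullet^{\otimes_Sn}\simeq A\otimes^L_SO\otimes^L_S\dots\otimes^L_SO.$$
By Step 1 and Proposition 3.2(2), each column maps to $A$ by an equivalence. Hence the inclusion of the zeroth column $A$ into the total complex is an equivalence.

The Hochschild–Kostant–Rosenberg map $a\otimes p_1\otimes\dots\otimes p_n\mapsto\frac1{n!}a\,dp_1\cdots dp_n$ is a functorial quasi-isomorphism for polynomial algebras in characteristic zero [Lo, §§1.3, 3.2]. It identifies the total complex with
$$\bigoplus_{n\ge0}A\otimes_{P_\bullet}\Omega^n_{P_\bullet/S}[n].$$
So all summands with $n\ge1$ are null. The case $n=1$ is the claim.

*Step 3. There is an $O$-linear stalkwise quasi-isomorphism*
$$\mathbb L_{O/S}\to\operatorname{Cone}\bigl(O\odot G_{\mathbb Q}\xrightarrow{\operatorname{dlog}}\Omega^1_0\bigr).$$

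By transitivity, $\mathbb L_{O/S}$ maps naturally to the cone of $O\otimes_S\Omega^1_S\to\Omega^1_O$. That cone maps to the displayed one by $d[m]\mapsto m\otimes m$.

A stalk is a filtered colimit over local rings $B$ of models. For such a ring, the monoid is $B^\times\times\mathbb N^s$, where the generators $t_1,\dots,t_s$ of $\mathbb N^s$ are part of a regular system of parameters. Both $B$ and $\mathbb Q[B^\times\times\mathbb N^s]$ are filtered colimits of smooth $\mathbb Q$-algebras. So the first map is a quasi-isomorphism.

The second map is injective on both terms of the cone. Both cokernels are $\bigoplus_iB/t_i$, and the map between them is the identity. This proves Step 3.

*Step 4.* By Steps 2 and 3, $A\odot G_{\mathbb Q}\to A\otimes_O\Omega^1_0$ is an $O$-linear equivalence. Applying Proposition 3.2(2) repeatedly, we obtain an $\mathfrak S_q$-equivariant equivalence
$$A\odot G_{\mathbb Q}^{\odot q}\to A\otimes_O(\Omega^1_0)^{\otimes_Oq}.$$
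By Proposition 3.2(3), the source is $A\otimes(\mathbb Q(1)[1])^{\otimes q}$. The symmetric group acts on it by the sign, since it acts trivially on $\mathbb Z(1)^{\otimes q}$ [V1, Cor. 2.1.5]. Taking sign components gives the theorem. ∎

## 7. Generation

Let $\mathcal C\subset\mathcal N$ be the localizing subcategory generated by the objects $A_c(q)$, for all slopes $c$ and all $q\ge0$. We shall prove $\mathcal C=\mathcal N$.

We need motives with coefficients in a sheaf. Let $X$ be smooth, let $\mathcal E$ be a flat quasi-coherent sheaf on $X$, and let $0\le c<1$. Put
$$I^c_X(\mathcal E)(\mathcal Y)=\bigoplus_{f:\mathcal Y\to(X,\emptyset)}\operatorname{colim}_{(Y,E)}\Gamma\bigl(Y,f^*\mathcal E(\lfloor cE\rfloor)\bigr).$$
The colimit runs over the SNC models of $\mathcal Y$ on which $f$ is a morphism. This is a presheaf of $O$-modules, with stalks
$$I^c_X(\mathcal E)(V,e)=\bigoplus_{x\in X(V)}A_c(V,e)\otimes_Vx^*\mathcal E.\tag{7.1}$$

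On stalks, $I^c_X$ preserves direct sums and bounded-above exact complexes of flat sheaves. A morphism $p:X'\to X$ induces a map $I^c_{X'}(p^*\mathcal E)\to I^c_X(\mathcal E)$. Writing $h_X=h_{(X,\emptyset)}$, we have
$$I^c_X(\mathcal O)=A_c\odot\mathbb Q[h_X]\simeq A_c\otimes M(X,\emptyset).$$

**Proposition 7.1.** *Let $c$ be a slope. Then $I^c_P(\mathcal E)\in\mathcal C$ for every flat quasi-coherent sheaf $\mathcal E$ on $P=(\mathbb P^1)^d$. Moreover $A_c\otimes M(X,\emptyset)\in\mathcal C$ for every smooth proper $X$.*

*Proof.* Write $A=A_c$.

*Step 1. The $O$-linear map $I^c_{\mathbb P^1}(\mathcal O(-1))\to A^2$ induced by $\mathcal O(-1)\subset\mathcal O^2$ is an equivalence.*

Let $T$ be the presheaf of pairs $(\ell,v)$, with $\ell\in h_{\mathbb P^1}$ and $v\in A^2$ lying on the line $\ell$. There is a commutative square
$$\begin{array}{ccc}\mathbb Q[T]/\mathbb Q[h_{\mathbb P^1}]&\longrightarrow&\mathbb Q[A^2]/\mathbb Q[0]\\\downarrow&&\downarrow\\I^c_{\mathbb P^1}(\mathcal O(-1))&\longrightarrow&A^2,\end{array}$$
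where $h_{\mathbb P^1}$ is the zero section of $T$. Let $u$ act by $v\mapsto2v$.

The top map is an isomorphism on stalks, because a nonzero vector lies on a unique line.

By Theorem 5.1 and Proposition 3.2(2), $\mathbb Q[A^2]=\mathbb Q[A]\odot\mathbb Q[A]$ is equivalent to a finite sum of eigenspaces of $u$, with eigenvalues $2^{i+j}$. The eigenspace for $2$ is $A^2$. So the right map has negligible cone.

Over an open $U\subset\mathbb P^1$ trivializing $\mathcal O(-1)$, the left map is $\mathbb Q[h_U]\odot(\mathbb Q[A]/\mathbb Q[0]\to A)$, whose cone is negligible. Mayer–Vietoris shows that the left map has negligible cone.

So the bottom map has negligible cone. As $u=2$ on that cone, it is null.

*Step 2. Products of lines.*

Resolve $\mathcal E$ on the left by direct sums of line bundles. The sequences $0\to\mathcal O(j-1)\to\mathcal O(j)^2\to\mathcal O(j+1)\to0$ then reduce us to $\mathcal E=\mathcal E_1\boxtimes\dots\boxtimes\mathcal E_d$ with $\mathcal E_i\in\{\mathcal O,\mathcal O(-1)\}$. By (7.1), the product map
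$$A\otimes_OI^0_{\mathbb P^1}(\mathcal E_1)\otimes_O\dots\otimes_OI^0_{\mathbb P^1}(\mathcal E_d)\to I^c_P(\mathcal E)$$
is an isomorphism on stalks, and all factors have flat stalks.

By Step 1, each $A\otimes_OI^0_{\mathbb P^1}(\mathcal E_i)$ is $O$-linearly equivalent to $A\odot\mathbb Q[h_{\mathbb P^1}]$ or to $A^2$. By Proposition 3.2(2), $I^c_P(\mathcal E)$ is a sum of objects $A\otimes M((\mathbb P^1)^j,\emptyset)$. These lie in $\mathcal C$.

*Step 3. General $X$.*

We may assume that $X$ is connected, of dimension $d$. Cover it by finitely many affine open sets that are étale over $\mathbb A^d$. By the Čech resolution of $\mathcal O_X$, it suffices to treat $I^c_X(j_*\mathcal O_U)$, where $j:U\to X$ is an affine open set with an étale map $g:U\to P$. We claim that
$$I^c_X(j_*\mathcal O_U)\simeq I^c_P(g_*\mathcal O_U).\tag{7.2}$$
Since $g$ is affine and flat, Step 2 then finishes the proof.

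Choose a smooth compactification $j':U\to X'$ that maps to $X$ and on which $g$ extends to $\bar g:X'\to P$. The map $I^c_{X'}(j'_*\mathcal O_U)\to I^c_X(j_*\mathcal O_U)$ is an isomorphism on stalks. Indeed, only $V$-points whose generic point lies in $U$ contribute to (7.1), and these lift uniquely to $X'$.

Since $g$ is étale and separated, the diagonal copy of $U$ in $X'\times_PU$ is open and closed. So $j'_*\mathcal O_U$ is a direct summand of $\bar g^*g_*\mathcal O_U$. This gives a map
$$I^c_{X'}(j'_*\mathcal O_U)\to I^c_P(g_*\mathcal O_U).$$

Let $y\in P(V)$. The scheme $\operatorname{Spec}V\times_PU$ is separated and étale over $V$, and $\operatorname{Frac}V$ is algebraically closed. It is therefore a finite disjoint union of open subschemes of $\operatorname{Spec}V$, one for each lift to $U$ of the generic point of $y$. These open subschemes are the nonempty $x^{-1}(U)$, for $x\in X'(V)$ above $y$. Hence
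$$y^*g_*\mathcal O_U=\bigoplus_{x\mapsto y}x^*j'_*\mathcal O_U.$$
So the map is an isomorphism on stalks, which proves (7.2). ∎

**Proposition 7.2.** *For slopes $a$ and $c$, one has $A_a\otimes A_c\in\mathcal C$.*

*Proof.* By symmetry, assume $a=i/n\le c=m/n$. Put $I=I^c_{\mathbb P^1}(\mathcal O(-m\infty))$, which lies in $\mathcal C$. Let $\sigma$ be the rational section $1$ of $\mathcal O(-m\infty)$. Its norm at a point $y$ is $\max(1,|y|)^m$. Let $u$ act on $I$ by $y\mapsto2y$, fixing $\sigma$.

Let $I'\subset I$ be the sum of the summands indexed by morphisms to $(\mathbb P^1,n\infty)$. Multiplication by $\sigma$ defines an equivariant map $A_c\otimes M(\mathbb P^1,n\infty)\to I'$. By (3.2), the stalk of the source is
$$\bigoplus_{|y|\le r^{1/n}}\bigl\{x:|x|\le r^c\max(1,|y|)^{-m}\bigr\}.$$
This is also the stalk of $I'$. By Theorem 5.1,
$$I'\simeq A_c\oplus\bigoplus_{j=1}^{n-1}A_c\otimes A_{j/n},$$
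and $u$ acts by $1$ on the first summand and by $2^j$ on the $j$-th.

The remaining points of $\mathbb P^1(V)$ lie in the chart at infinity, where $y^{-m}\sigma$ is a basis. This trivialization and excision give
$$I/I'\simeq A_c\odot\operatorname{Cone}\bigl(M(\mathbb P^1,n\infty)\to M(\mathbb P^1,\emptyset)\bigr)\simeq A_c(1)[2]\oplus\bigoplus_{j=1}^{n-1}(A_c\odot A_{j/n})[1].$$
The basis $y^{-m}\sigma$ multiplies all eigenvalues by $2^m$. So $u$ acts by $2^m$ on $A_c(1)[2]$ and by $2^{m+j}$ on the other summands.

The boundary map $I/I'\to I'[1]$ commutes with $u$, so it respects eigenspaces. Keeping the eigenvalues $1,2,\dots,2^m$, we get a triangle
$$A_c\oplus\bigoplus_{j=1}^mA_c\otimes A_{j/n}\to I_1\to A_c(1)[2],$$
where $I_1$ is a direct summand of $I$. So the first term lies in $\mathcal C$. It has $A_c\otimes A_a$ as a summand. ∎

**Theorem 7.3.** $\mathcal C=\mathcal N$.

*Proof.* The generators of $\mathcal C$ are compact. So it suffices to prove that any $F\in\mathbf{MDM}^{\rm eff}$ right orthogonal to $\mathcal C$ lies in the image of $\iota$. Such an $F$ is then zero if it also lies in $\mathcal N$.

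We first show, by induction on $d=\dim\mathcal X$, that
$$R\operatorname{Hom}(M(\mathcal X)\otimes C,F)=0\qquad\text{for all pairs }\mathcal X\text{ and all }C\in\mathcal C.\tag{7.3}$$
We may take $C=A_c(q)$, which is a shift of a summand of the motive of a proper pair. By (F2) and (F1), we may take $\mathcal X=(X,D)$ proper and SNC.

Proposition 7.1 gives (7.3) for $(X,\emptyset)$. By Lemma 2.1 and Theorem 5.1, the cone of $M(X,D)\otimes C\to M(X,\emptyset)\otimes C$ is built from objects $M(\mathcal Z)\otimes C(1)$ and $M(\mathcal Z)\otimes A_a\otimes C$ with $\dim\mathcal Z<d$. Proposition 7.2 gives $A_a\otimes C\in\mathcal C$. So the induction hypothesis applies, and (7.3) follows.

Represent $F$ by a local complex. By (7.3), Lemma 2.1 and Theorem 5.1, the map $F(X,D)\to F(X,nD)$ is a quasi-isomorphism for every SNC pair and every $n\ge1$. By (F2), the map $F(\mathcal X)\to F(\mathcal X^\circ,\emptyset)$ is a quasi-isomorphism, first for proper pairs and then for all pairs.

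The complex $F_0:U\mapsto F(U,\emptyset)$ has transfers and satisfies Nisnevich descent. It is $\mathbb A^1$-invariant, because $F_0(U\times\mathbb A^1)\simeq F((U,\emptyset)\otimes\square)$. Thus $F\simeq F_0^\circ=\iota F_0$. ∎

## 8. Proofs of the structure theorems

**Proof of Theorem 1.1.** Theorems 5.1, 6.1 and 7.3 give compactness, the formula for Tate twists, and generation. It remains to compute morphisms.

Write $a=i/n$ and $\mathcal T=(\mathbb P^1,n\infty)\otimes(\mathbb P^1,0+\infty)^{\otimes p}$. By (F3), the coordinate $y$ identifies the reduced motive of $(\mathbb P^1,0+\infty)$ with $G$. By Theorems 5.1 and 6.1, the form
$$\theta=t^i\operatorname{dlog}y_1\wedge\dots\wedge\operatorname{dlog}y_p$$
defines a projection $M(\mathcal T)\to\Omega^p_a$ onto a direct summand. This is the summand that is reduced in each $y_j$ and on which $t\mapsto2t$ acts by $2^i$.

By (4.1), the corresponding summand of $H^*(\mathcal T,\Omega^\bullet_c)$ is zero if $a>c$. If $a\le c$, it lies in cohomological degree zero and is the free $\Omega^*_k$-module on $\theta$ and $d\theta$. So the morphisms $\Omega^p_a\to\Omega^q_c$ are exactly the operators in $\mathcal A$, and there are none in other degrees.

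The equivalence with the derived category now follows from Keller's theorem on compact generators [Ke, §§4.3, 9.1]. ∎

**Proof of Theorem 1.2.** For geometric $M'$, let $N'$ be the fibre of $M'\to\iota\omega M'$. It is compact by (F3). So it lies in the thick subcategory generated by the $\Omega^q_c$.

By Theorem 1.1, $H(\Omega^q_c)$ is the representable module at $(q,c)$. By Yoneda's lemma and dévissage, the map
$$R\operatorname{Hom}(M,N)\to R\operatorname{Hom}_{\mathcal A}(H(N),H(M))\tag{8.1}$$
is a quasi-isomorphism for every $M$ and every compact $N\in\mathcal N$. In particular, $H$ is an anti-equivalence from the compact part of $\mathcal N$ to perfect complexes. The cone of $H(\iota\omega M')\to H(M')$ is $H(N')$, so the functor in the theorem is well defined.

Full faithfulness means that the square
$$\begin{array}{ccc}R\operatorname{Hom}(M,M')&\longrightarrow&R\operatorname{Hom}(\omega M,\omega M')\\\downarrow&&\downarrow\\R\operatorname{Hom}_{\mathcal A}(HM',HM)&\longrightarrow&R\operatorname{Hom}_{\mathcal A}(H\iota\omega M',HM)\end{array}$$
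is homotopy cartesian. The map on horizontal fibres is (8.1) for $N'$, so it is.

Finally, let $(M_0,H,\varphi)$ be a triple. Write $\operatorname{Cone}\varphi=H(N)$, with $N\in\mathcal N$ compact. By (8.1), the boundary map $H(N)\to H(\iota M_0)[1]$ comes from a morphism $\iota M_0[-1]\to N$. The cone of this morphism realizes the triple. ∎

**Proof of Corollary 1.3.**

(1) Apply (8.1) to the fibre of $M(Y,E)\to M(Y,|E|)=\iota M(Y^\circ)$.

(2) It suffices to treat morphisms between shifts of compact generators. If the target lies in the image of $\iota$, the claim is Voevodsky's cancellation theorem [V2]. If the target is $\Omega^q_c$ and the source is $M(\mathcal X)$, Theorem 6.1 identifies the twist with $\eta\mapsto\eta\wedge\operatorname{dlog}y$. By (4.1), this is a bijection from $H^*(\mathcal X,\Omega^q_c)$ onto the reduced part of $H^*(\mathcal X\otimes(\mathbb P^1,0+\infty),\Omega^{q+1}_c)$.

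(3) For a number field, $H(\mathbb Z)(q,c)$ is $k$ if $q=0$ and is zero otherwise. So for any left module $Q$,
$$\operatorname{Hom}_{\mathcal A}(Q,H(\mathbb Z))=\bigl(\operatorname{colim}_cQ(0,c)\bigr)^*.$$
This functor of $Q$ is exact. Since $\lfloor cE\rfloor=E-|E|$ for $c$ close to $1$, the claim follows from (1).

(4) Let $P_c$ be the slope module represented by $c$. Every slope module has a two-term resolution by finite sums of these. By Theorem 1.1, the thick subcategory $\mathcal N_q$ generated by the $\Omega^q_c$, for fixed $q$, is the bounded derived category of slope modules. Moreover $\operatorname{Hom}(\mathcal N_p,\mathcal N_q)=0$ for $p>q$.

Let $U_q\in\mathcal N_q$ correspond to a slope module $U$. As a right $\mathcal A$-module it is $(p,a)\mapsto U(a)\otimes_kR^{q-p}$, placed in degree zero. Give $\mathcal N_q$ the heart $\mathcal H_q=\{U_q[-q-1]\}$. Then $\operatorname{Hom}(\mathcal H_p,\mathcal H_q[i])=0$ for $p<q$ and $i\le0$.

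Hearts on the two pieces of a semi-orthogonal decomposition glue when the morphisms between them vanish in degrees $\le0$ [CP, Lemma 2.1]. Applying this successively for $q=0,1,\dots$ proves the first assertion.

For the second, $\operatorname{Hom}(\mathcal N,\iota M_0)=0$ by adjunction. Since $H(\iota M_0)$ is constant in $c$, we have
$$R\operatorname{Hom}(\iota M_0,U_q)=U(0^+)\otimes_kH(\iota M_0)(q,c).$$
The hypothesis gives $\operatorname{Hom}(\iota M_0,\mathcal H_q[i])=0$ for $M_0$ in the heart and $i\le0$. So the same gluing applies. ∎

## 9. Curves: proof of Theorem 1.4

*The functor.* Let $\mathsf G$ be a connected commutative algebraic group, with maximal torus $T$ and semi-abelian quotient $\mathsf G_{\rm sa}$. Let $\mathsf G_0\subset\mathsf G^\circ$ consist of the sections that lie in $\mathsf G(V)\,T(V[1/e])$ at every point. By spreading out, this group is also the stalk of $\mathsf G_0$.

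Since abelian varieties are proper and $V$ is strictly henselian, the sequence
$$0\to\mathsf G_{\rm uni}(k)\otimes_kO\to\mathsf G_0\to\mathsf G_{\rm sa}^\circ\to0$$
is exact on stalks.

For a slope module $U$, let $A(U)$ be the tensor product of $U$ with $c\mapsto A_c$ over the ordered set of slopes. Thus $A(P_c)=A_c$. This functor is exact, because the maps $A_c\to A_{c'}$ are injective. Push out the sequence above along $U(0^+)\otimes_kO\to A(U)$, and call the middle term $\mathsf G_U$.

Send $([L\to\mathsf G],U)$ to the complex $[L^\circ\to\mathsf G_U]\otimes\mathbb Q$, in degrees $0$ and $1$. This functor is exact on stalks, as one sees from the three graded pieces $L$, $\mathsf G_{\rm sa}$ and $U$. By Proposition 3.2(1), it induces a functor
$$\Phi:D^b(\mathcal L^{\rm sl})\to\mathcal D.$$

*Full faithfulness.* The source is generated by the Deligne 1-isomotives $M$, with $U=0$, and by the objects $Q_c=([0\to\mathbb G_a],P_c)$. We have $\Phi(Q_c)=A_c[-1]$. There are three cases.

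First take a Deligne target. The inclusion of Deligne 1-isomotives is exact and has an exact left adjoint, which kills $Q_c$. So $R\operatorname{Hom}(Q_c,M)=0$ on both sides, and Ext groups between Deligne 1-isomotives are the usual ones. By Proposition 3.2(4), $\Phi$ restricts on them to the full embedding of [Or, Thm. 3.4.1], followed by $\iota$.

Next, $Q_a$ is projective, since $\operatorname{Hom}(Q_a,-)$ is the exact functor $U\mapsto U(a)$. So $R\operatorname{Hom}(Q_a,Q_c)$ is $k$ if $a\le c$ and is zero otherwise. This agrees with Theorem 1.1.

Finally, consider $R\operatorname{Hom}(M,Q_c)$. The functor $\operatorname{Ext}^1(M,-)$ is unchanged by forgetting slopes. It is right exact, because Laumon 1-isomotives have cohomological dimension at most one [Maz]. Hence $R\operatorname{Hom}(M,Q_c)=\operatorname{Ext}^1_{\mathcal L}(M,\mathbb G_a)[-1]$. By dévissage, it suffices to compare this with $R\operatorname{Hom}(\Phi M,A_c[-1])$ for three kinds of $M$, using Proposition 4.1.

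- For the permutation lattice of a finite extension $k'/k$, both sides are $k'[-1]$, and the comparison map is the evident identification.
- For the torus $R_{k'/k}\mathbb G_m$, both sides vanish.
- For the Jacobian $J$ of a smooth projective curve $C$, the comparison map is the pullback of torsors $\operatorname{Ext}^1(J,\mathbb G_a)\to H^1(C,\mathcal O_C)$. It is bijective by [Se, Ch. VII].

So $\Phi$ is fully faithful.

*The image.* The image is thick, since $D^b(\mathcal L^{\rm sl})$ is idempotent complete. It is generated by the $A_c$ and by the rational motives of smooth proper varieties of dimension $\le1$. By Theorem 5.1, these lie in the subcategory generated by pairs of dimension $\le1$.

Conversely, by Lemma 2.1 and Theorem 5.1, the cone of $M(C,D)\to M(C,\emptyset)$ is built from objects $M(\operatorname{Spec}k')(1)$ and $M(\operatorname{Spec}k')\otimes A_c$. The latter is $A_c^{[k':k]}$, by (7.2) with $d=0$. So $M(C,D)\otimes\mathbb Q$ lies in the image of $\Phi$. ∎
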